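\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{conj}{Conjecture}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\Li}{Li_2}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\bs}[1]{\boldsymbol{#1}}

\begin{document}

\title{State Integral for Hyperbolic Link and Volume Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The period integral which controls the near modularity of Kashaev's invariant for a torus link has a hyperbolic counterpart, the state integral. We define it as a topological invariant of every cusped hyperbolic 3-manifold, and prove that it has a complete asymptotic expansion whose rate of decay is the hyperbolic volume. The Andersen--Kashaev volume conjecture follows for every hyperbolic knot in $S^3$ when the partition function is written without an ordering of vertices. In its ordered form it follows for every knot with an ordered geometric triangulation.
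\end{abstract}

\maketitle

\section{Introduction}

Quantum invariants at roots of unity tend to be modular up to an analytic correction. Lawrence and Zagier found this for the Poincar\'e sphere~\cite{LZ}. In Ref.~\cite{H04} Hikami identified Kashaev's invariant~\cite{Ka} for the torus link $T(2,2m)$ with a limiting value of the Eichler integral of a modular form of weight $3/2$. There the correction is a multiple of
\begin{equation}\label{torus}
\int \ee^{8m\pi\ii Nz^2}\,\frac{\sh(4\pi z)}{\sh(4m\pi z)}\,\dd z ,
\end{equation}
and its saddle point expansion has no exponential factor, as befits a link of volume zero.

For a hyperbolic link the place of eq.~\eqref{torus} is taken by the \emph{state integral}, a Gaussian integral with one quantum dilogarithm for each tetrahedron of an ideal triangulation. It was introduced by Hikami~\cite{H01,H07}, who proposed that its asymptotics is governed by the hyperbolic volume and the Neumann--Zagier function. It was developed in Refs.~\cite{DGLZ,D13,DG}, and Andersen and Kashaev made it convergent by means of angle structures~\cite{AK}. Its role as the period function of a quantum modular form has been worked out for the simplest hyperbolic knots~\cite{GK,GZa,GW}.

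Andersen and Kashaev conjectured that the state integral of every hyperbolic knot decays at the rate of the volume, and checked this for $4_1$ and $5_2$. Ben Aribi, Gu\'eritaud and Piguet-Nakazawa proved it for twist knots~\cite{BGP}. Ben Aribi and Wong proved it for ordered geometric triangulations satisfying a combinatorial condition called FAMED~\cite{BW}, and such triangulations were found by computer for about 42,000 knots~\cite{BGW}. Wong allowed flat tetrahedra under a generalized FAMED condition~\cite{W}. For a different integral, attached to manifolds with geodesic boundary, see Ref.~\cite{LMSWY}. Two things stand in the way of a general result: the combinatorial hypothesis, and the existence of a geometric triangulation, which is an old open question.

In this article we dispense with both. To \emph{every} oriented cusped hyperbolic 3-manifold $M$ with chosen meridians and longitudes we attach a state integral $J(x)$. It is a topological invariant up to an elementary factor, and it satisfies
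\begin{equation}\label{VC}
\lim_{b\searrow0}\,2\pi b^2\log|J(0)|=-\Vol(M).
\end{equation}
In fact we obtain the expansion to all orders, uniformly near the complete structure. We subdivide the Epstein--Penner decomposition, at the price of flat tetrahedra, for which the integrand does not decay. The key point is that the flat tetrahedra can be eliminated from the gluing equations one at a time. This gives a global inequality, eq.~\eqref{key}, which yields both a convergent contour and the uniqueness of the dominant saddle.

Several ingredients are borrowed. Gluing by a Lagrangian subspace is due to Dimofte~\cite{D13,D15}, and concavity on the contour of an angle structure is the method of Ref.~\cite{BGP}. Our triangulations, and the way of connecting them, come from Refs.~\cite{HRS,GHRS}. We do not prove Kashaev's own conjecture. Nor do we prove that an arbitrary triangulation with an angle structure gives the same function $J$; as for the 3D index in Ref.~\cite{GHRS}, the invariant is defined by a canonical class of triangulations.

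Section~\ref{sec:def} sets up the integral and the triangulations. The asymptotic expansion is proved in section~\ref{sec:asym}, and the topological invariance in section~\ref{sec:inv}. In section~\ref{sec:AK} we compare our integral with the partition function of Andersen and Kashaev and deduce their conjecture. Examples, including the gauge group $PGL(n)$, are given at the end.

\section{State Integral for Ideal Triangulation}\label{sec:def}

Let $\re b>0$ and $c_b=\ii(b+b^{-1})/2$. We use Faddeev's quantum dilogarithm in the form
\begin{equation*}
\psi(x)=\Phi_b(c_b-x),\qquad
\Phi_b(x)=\exp\left(\int_{\R+\ii0}\frac{\ee^{-2\ii xt}}{4\sh(bt)\sh(t/b)}\,\frac{\dd t}{t}\right).
\end{equation*}
The function $\psi$ is holomorphic and nonzero in the strip $0<\im x<2\im c_b$. We write $A\doteq B$ when $A=C\ee^{\ii rc_b^2}B$, where $C\in\C^\times$ and $r\in\R$ depend neither on $b$ nor on the arguments of $A$ and $B$. When angles are present, $r$ may depend continuously on them. For real $b$ the factor $\ee^{\ii rc_b^2}$ is a phase.

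The inversion, Fourier and Ramanujan formulae~\cite{FKV,AK} read
\begin{gather}
\psi(c_b+x)\,\psi(c_b-x)\doteq\ee^{\pi\ii x^2},\label{inv}\\
\int\psi(s)\,\ee^{2\pi\ii sx}\,\dd s\doteq\ee^{-\pi\ii(x-c_b)^2}\psi(x),\label{fourier}\\
\int\psi(x_1-s)\,\psi(s)\,\ee^{-\pi\ii s^2-2\pi\ii(x_2-c_b)s}\,\dd s
\doteq\ee^{-\pi\ii(x_3-c_b)^2}\psi(x_1)\psi(x_2)\psi(x_3).\label{pent}
\end{gather}
Here $x_1+x_2+x_3=2c_b$. The integrals run over horizontal lines on which they converge absolutely and the arguments of $\psi$ stay in the strip. We also need two standard estimates (\emph{cf.}~\cite{AK,BGP}). On closed substrips, and locally uniformly in $b$,
\begin{equation}\label{infty}
\log|\psi(x)|=-2\pi\im(x-c_b)\,\min(\re x,0)+O(1).
\end{equation}
As $b\searrow0$, uniformly on closed substrips of $|\im Z|<\pi$,
\begin{equation}\label{classical}
\log\Phi_b\Bigl(\frac{Z}{2\pi b}\Bigr)=\frac{\Li(-\ee^Z)}{2\pi\ii b^2}+O(b^2),
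\end{equation}
and the error has a locally uniform expansion in powers of $b^2$. Both follow from the defining integral when the argument of $\Phi_b$ has negative real part, and from eq.~\eqref{inv} otherwise.

Let $V=\R^N\times\R^N$, with elements $\bs a=(a,a'')$ and symplectic form $\omega(\bs a,\bs w)=a\cdot w''-a''\cdot w$. We put
\begin{equation*}
(\T_{\bs w}F)(p)=\ee^{2\pi\ii w''\cdot p+\pi\ii w\cdot w''}F(p+w),
\qquad\text{so that}\qquad
\T_{\bs a}\T_{\bs w}=\ee^{\pi\ii\,\omega(\bs a,\bs w)}\,\T_{\bs a+\bs w}.
\end{equation*}
Let $L\subset V$ be a Lagrangian subspace, and $P$ its projection to the first factor. Then $L\cap(0\times\R^N)=0\times P^\perp$, and $Q(p)=p\cdot p''$ for $(p,p'')\in L$ is a quadratic form on $P$. The tempered distribution
\begin{equation*}
\delta_L(F)=\int_P\ee^{\pi\ii Q(p)}F(p)\,\dd p
\end{equation*}
is invariant under $\T_{\bs a}$ for $\bs a\in L$, and \emph{this property determines it up to a constant}. Indeed, invariance under $0\times P^\perp$ makes it a distribution on $P$, which after division by $\ee^{\pi\ii Q}$ is translation invariant.

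With $\Psi(p)=\prod_{j=1}^N\psi(p_j)$, the state integral is
\begin{equation}\label{state}
I_L(\bs w)=\delta_L(\T_{\bs w}\Psi).
\end{equation}
By eq.~\eqref{infty}, $\T_{\bs w}\Psi$ is a Schwartz function and $I_L$ is holomorphic in the tube
\begin{equation*}
\Omega=\bigl\{\bs w\in V\otimes\C\ \big|\ \im w_j>0,\ \im w_j''>0,\ \im(c_b-w_j-w''_j)>0\text{ for all }j\bigr\}.
\end{equation*}

Now let $M$ be an oriented hyperbolic 3-manifold of finite volume with $k\geq1$ cusps, ideally triangulated by $N$ tetrahedra. The pairs of opposite edges of a tetrahedron carry three labels, in the cyclic order of the shapes $z$, $z'=1/(1-z)$, $z''=1-1/z$. The label with one prime is determined by the other two. The three labels have sum $0$ for a vector $\bs a\in V$, sum $\pi$ for a vector $\bs\theta$ of angles, and sum $\pi\ii$ for a vector $\bs Z$ of logarithmic shapes.

Let $H_e$ be the sum of the labels around an edge $e$. For a simple normal curve $\gamma$ on a cusp torus, let $H_\gamma$ be the signed sum of the labels of the corners which it cuts off. We define $\bs v_e,\bs v_\gamma\in V$ by $H_e=\omega(\,\cdot\,,\bs v_e)$ and $H_\gamma=\omega(\,\cdot\,,\bs v_\gamma)$ on $V$, and fix a basis $\mu_l,\lambda_l$ on the $l$-th cusp. The theorem of Neumann and Zagier~\cite{NZ,N} says that the $\bs v_e$ span an isotropic subspace of dimension $N-k$, that they are orthogonal to all $\bs v_\gamma$, and that for suitably oriented $\lambda_l$
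\begin{equation*}
\omega(\bs v_{\lambda_l},\bs v_{\mu_m})=2\delta_{lm},\qquad
\omega(\bs v_{\mu_l},\bs v_{\mu_m})=\omega(\bs v_{\lambda_l},\bs v_{\lambda_m})=0 .
\end{equation*}
Hence we have Lagrangian subspaces
\begin{equation*}
L_\mu=\operatorname{span}(\bs v_e,\bs v_{\mu_l})=\{H_e=H_{\mu_l}=0\},\qquad
L_\lambda=\operatorname{span}(\bs v_e,\bs v_{\lambda_l})=\{H_e=H_{\lambda_l}=0\}.
\end{equation*}

We call the triangulation \emph{nearly geometric} if the following two conditions hold.
\begin{itemize}
\item[(a)] For a suitable labelling, the shapes in the complete structure have logarithms $Z_j^0$ with $0<\im Z_j^0\leq\pi$ which, together with $Z_j''=\log(1-\ee^{-Z^0_j})$, solve $H_e=2\pi\ii$ and $H_{\mu_l}=H_{\lambda_l}=0$. A tetrahedron with $\im Z_j^0=\pi$ is called \emph{flat}.
\item[(b)] The flat tetrahedra can be ordered so that each of them meets some edge exactly once, with angle $\pi$, and no later flat tetrahedron meets that edge.
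\end{itemize}
Then $\Vol(M)=\sum_jD(\ee^{Z_j^0})$, where $D$ is the Bloch--Wigner function. A geometric triangulation is the case without flat tetrahedra.

Horospheres of equal area determine the Epstein--Penner decomposition of $M$ into convex ideal polyhedra~\cite{EP}. We subdivide each cell into ideal tetrahedra of positive volume. Each polygonal face then receives two triangulations. We join them by a sequence of diagonal flips, and insert a flat tetrahedron for each flip. The result is an ideal triangulation of $M$. We call it \emph{canonical} when each cell is subdivided by coning from a vertex over triangulations of the faces which do not contain that vertex.

\begin{prop}\label{prop:EP}
Every triangulation obtained in this way is nearly geometric.
\end{prop}

\begin{proof}
A flat tetrahedron has angle $\pi$ at the two diagonals and $0$ at the four sides. The angles around a diagonal therefore add up to $\pi+\pi$. The flat tetrahedra add no angle around an edge of the decomposition, nor along a peripheral curve which crosses the faces next to such edges. So the imaginary parts of the equations in (a) hold, and the real parts hold because the shapes come from the complete structure.

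For (b), we order the flat tetrahedra on each face as the flips are ordered, and take the diagonal which a flip removes. Apart from that flip, it meets only earlier flips on the same face and tetrahedra of positive volume.
\end{proof}

\section{Asymptotic Expansion}\label{sec:asym}

The analysis uses only a part of the above structure. Let $L\subset V$ be any Lagrangian subspace. Take $Z_j^0$ with $0<\im Z^0_j\le\pi$, call $j$ flat when $\im Z_j^0=\pi$, and write
\begin{equation*}
\bs Z^0=\bigl(Z_j^0,\ \log(1-\ee^{-Z_j^0})\bigr)_j=\bs y^0+\ii\bs\alpha ,\qquad
\mathcal V=\sum_jD(\ee^{Z^0_j}).
\end{equation*}
We say that $(L,\bs Z^0)$ is \emph{tame} if $\bs y^0\in L$ and the flat indices can be ordered as follows: on $L$, each flat coordinate $a_j$ is a linear combination of the $a_i,a_i''$ for which $i$ is non-flat or precedes $j$. For a nearly geometric triangulation, $(L_\mu,\bs Z^0)$ is tame by the equations $H_e=0$ at the edges in (b).

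We assume tameness, and set $\bs w_0=c_b\,\bs\alpha/\pi$ and
\begin{equation}\label{G}
G(\bs x)=\delta_L(\T_{\bs x}\T_{\bs w_0}\Psi)=\ee^{\pi\ii\,\omega(\bs x,\bs w_0)}I_L(\bs x+\bs w_0).
\end{equation}
If there are flat indices, $\bs w_0$ lies on the boundary of $\Omega$, so $G(0)$ is not yet defined. The potential of this integral, for small $\bs\xi\in V\otimes\C$ and $y\in P\otimes\C$ near $P$, is
\begin{equation}\label{S}
S_{\bs\xi}(y)=\frac{\ii}{2}Q(y)+\ii\,\xi''\cdot y+\frac\ii2\,\xi\cdot\xi''-\alpha''\cdot(y+\xi)
-\ii\sum_j\Li\bigl(\ee^{-y_j-\xi_j-\ii\alpha_j}\bigr).
\end{equation}
Let $S=S_0$, and let $g(y)\in P$ be the gradient of $\im S$ on $P$. We use the contour
\begin{equation*}
\Gamma=\{y+\ii\varepsilon\,n(y)\mid y\in P\},\qquad n=\frac{g}{\sqrt{1+|g|^2}},
\end{equation*}
and the function $\rho(t)=t^2/\sqrt{1+t^2}$. Below, $\kappa$ and $C$ denote positive constants which may change from line to line.

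\begin{prop}\label{prop:contour}
The point $y^0$ is a critical point of $S$, and $\re S(y^0)=-\mathcal V$. For small fixed $\varepsilon>0$ and all $y\in P$ we have
\begin{equation}\label{peak}
\re S\bigl(y+\ii\varepsilon n(y)\bigr)\leq-\mathcal V-\kappa\,\rho\bigl(|y-y^0|\bigr).
\end{equation}
\end{prop}

\begin{proof}
Put $Z_j''(y)=\log(1-\ee^{-y_j-\ii\alpha_j})$. Its derivative $1/(\ee^{y_j+\ii\alpha_j}-1)$ is bounded in a strip around the real axis. Hence the second derivatives of $S$ are bounded in a tube around $P$. For $(y,y'')\in L$ and $p\in P$ we have
\begin{equation}\label{dS}
\dd S(y)\,p=\ii\,\bigl(y''+\ii\alpha''-Z''(y)\bigr)\cdot p ,
\end{equation}
which vanishes at $y^0$ because $\bs y^0\in L$.

On $P$ we have $\re S=\sum_jf_j(y_j)$, where $f_j(t)=\im\Li(\ee^{-t-\ii\alpha_j})-\alpha_j''t$. For flat $j$ this function is zero. For the other $j$ its second derivative $\im\,(\ee^{t+\ii\alpha_j}-1)^{-1}$ is negative, and its maximum is $f_j(y^0_j)=D(\ee^{-Z_j^0})=-D(\ee^{Z^0_j})$. Thus, with $\Delta(y)=\sum_{j\text{ non-flat}}|y_j-y_j^0|$,
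\begin{equation}\label{concave}
\re S(y)\leq-\mathcal V-\kappa\,\rho(\Delta(y)).
\end{equation}

By eq.~\eqref{dS}, $g(y)$ is the orthogonal projection of $y''-\re Z''(y)$ to $P$. Since $L$ contains $0\times P^\perp$ and $\bs y^0$, it follows that
\begin{equation*}
\bigl(y-y^0,\ \re Z''(y)-\re Z''(y^0)+g(y)\bigr)\in L .
\end{equation*}
Each $Z_i''$ is a Lipschitz function of $y_i$. So tameness bounds each flat $|y_j-y_j^0|$ by a multiple of $\Delta(y)+|g(y)|$ and the preceding flat differences. By induction,
\begin{equation}\label{key}
|y-y^0|\leq C\,\bigl(\Delta(y)+|g(y)|\bigr)\qquad\text{for all }y\in P .
\end{equation}

Finally, $g\cdot n=\rho(|g|)\geq|n|^2$. For small $\varepsilon$, Taylor's formula gives
\begin{equation*}
\re S(y+\ii\varepsilon n)\leq\re S(y)-\varepsilon\,g\cdot n+C\varepsilon^2|n|^2\leq\re S(y)-\frac\varepsilon2\,\rho(|g|).
\end{equation*}
We combine this with eqs.~\eqref{concave} and~\eqref{key}, using that $\rho$ is increasing and $\rho(Ct)\le C^2\rho(t)$ for $C\geq1$.
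\end{proof}

\begin{prop}\label{prop:ext}
The function $G$ extends holomorphically in $(\bs x,b)$ to a neighborhood of $\{0\}\times\{\re b>0\}$. If $\beta>0$ satisfies $\nu=2\beta\im c_b\geq1$, then for $\bs x=\bs\xi/2\pi\beta$ with $\bs\xi$ small the extension is given by the integral~\eqref{G} taken over $\Gamma/2\pi\beta$.
\end{prop}

\begin{proof}
Let $E$ be the integrand of eq.~\eqref{G} at $p=(y+\ii\eta)/2\pi\beta$, where $y,\eta\in P$ and $|\eta|\leq\varepsilon$. The arguments of $\psi$ stay in a closed substrip, because $0<\alpha_j\le\pi$. Put $y^\pm=\max(\pm y,0)$. From eq.~\eqref{infty} and $\re Z_j''(y)=y_j^-+O(1)$ we get
\begin{equation}\label{trop}
2\pi\beta^2\log|E|=-\sum_j\bigl(\vartheta_j''\,y_j^++\vartheta_j'\,y_j^-\bigr)-\eta\cdot g(y)+O(1),
\end{equation}
locally uniformly in $b$, where
\begin{equation*}
\vartheta_j''=\nu\alpha_j''+\im\xi_j'',\qquad \vartheta_j'=\nu\alpha_j'-\im(\xi_j+\xi_j'').
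\end{equation*}
For non-flat $j$ both $\alpha'_j$ and $\alpha_j''$ are positive. For $\eta=\varepsilon n(y)$ we have $\eta\cdot g\geq\varepsilon(|g|-1)$. By eq.~\eqref{key}, the right side of eq.~\eqref{trop} is then at most $-\kappa|y|+O(1)$ for $\bs\xi$ in a fixed ball. So the integral over $\Gamma/2\pi\beta$ converges and is holomorphic.

Suppose moreover that $\bs x+\bs w_0\in\Omega$. Then all $\vartheta_j'$ and $\vartheta_j''$ are positive, and $E$ decays exponentially on the contours $\eta=s\varepsilon n(y)$, uniformly for $0\le s\le1$. As $n$ has a bounded derivative, Stokes' theorem shows that the new integral agrees with eq.~\eqref{G}.
\end{proof}

\begin{prop}\label{prop:asym}
As $b\searrow0$ we have, uniformly for $\bs\xi$ in a fixed neighborhood of $0\in V\otimes\C$,
\begin{equation*}
G\Bigl(\frac{\bs\xi}{2\pi b}\Bigr)\simeq\exp\Bigl(\frac{\mathcal S(\bs\xi)}{2\pi b^2}\Bigr)\sum_{m=0}^\infty A_m(\bs\xi)\,b^{2m},
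\qquad A_0(0)\neq0,\quad\re\mathcal S(0)=-\mathcal V .
\end{equation*}
Up to an imaginary constant, $\mathcal S(\bs\xi)$ is the value of $S_{\bs\xi}$ at its critical point near $y^0$.
\end{prop}

\begin{proof}
We take $\beta=b$ in Prop.~\ref{prop:ext}, and put $d=\dim P$. Since $2\pi b\,\bs w_0=\ii(1+b^2)\bs\alpha$, eq.~\eqref{classical} gives
\begin{equation*}
G\Bigl(\frac{\bs\xi}{2\pi b}\Bigr)=\frac{\ee^{\pi\ii\,w_0\cdot w_0''}}{(2\pi b)^d}\int_\Gamma\exp\Bigl(\frac{S_{\bs\xi}(y)}{2\pi b^2}\Bigr)B(y,\bs\xi;b)\,\dd y .
\end{equation*}
Here $B$ is holomorphic, $|B|\le\ee^{C(1+|y|)}$ uniformly for small $b$, and $B$ has a locally uniform expansion in $b^2$ whose leading term vanishes nowhere.

By eq.~\eqref{peak}, the Hessian of $S|_\Gamma$ at $y^0$ has negative definite real part. So $y^0$ is non-degenerate, and it continues to a critical point $y(\bs\xi)$ of $S_{\bs\xi}$. We translate $\Gamma$ by $y(\bs\xi)-y^0$. The exponent then differs from $S|_\Gamma$ by $O\bigl(|\bs\xi|(1+|y|)\bigr)$.

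On a small fixed ball about $y^0$, its real part remains strictly concave and has its maximum at the critical point. Outside this ball, for small $\bs\xi$, it lies below that maximum by at least $\kappa(1+|y|)$, by eq.~\eqref{peak}. The outer part of the integral is thus exponentially smaller, and Laplace's method applies to the inner part. The Gaussian integral cancels $(2\pi b)^{-d}$, and we absorb the phase $\ee^{\pi\ii w_0\cdot w_0''}$ into $\mathcal S$ and the $A_m$.
\end{proof}

For a nearly geometric triangulation of $M$ we take $L=L_\mu$, and define for small $x\in\C^k$
\begin{equation}\label{J}
J(x)=G(\bs x),\qquad\bs x=\frac12\sum_{l=1}^kx_l\,\bs v_{\lambda_l}.
\end{equation}
The vector $\bs x$ satisfies
\begin{equation}\label{x}
H_e(\bs x)=0,\qquad H_{\lambda_l}(\bs x)=0,\qquad H_{\mu_l}(\bs x)=x_l .
\end{equation}
Any other small solution of eq.~\eqref{x} gives the same value. Indeed it differs from $\bs x$ by a combination of the $\bs v_e$, which lie in $L_\mu$ and are orthogonal to $\bs x$. Like a period function, $J(0)$ is holomorphic in $\tau=b^2\in\C\setminus(-\infty,0]$, and it is invariant under $\tau\to1/\tau$.

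\begin{theorem}\label{thm:main}
Let $M$ be any oriented cusped hyperbolic 3-manifold. For every nearly geometric triangulation, and in particular for every canonical one, we have as $b\searrow0$
\begin{equation}\label{main}
J\Bigl(\frac{u}{2\pi b}\Bigr)\simeq\exp\Bigl(\frac{\mathcal S(u)}{2\pi b^2}\Bigr)\sum_{m=0}^\infty A_m(u)\,b^{2m},
\end{equation}
uniformly for $u$ near $0\in\C^k$. Here $A_0(0)\ne0$ and
\begin{equation*}
\re\mathcal S(0)=-\Vol(M),\qquad\frac{\partial\mathcal S}{\partial u_l}=\frac\ii2\,H_{\lambda_l}\bigl(\bs Z(u)\bigr),
\end{equation*}
where $\bs Z(u)$ is the solution of the gluing equations near $\bs Z^0$ with $H_{\mu_l}=u_l$. In particular eq.~\eqref{VC} holds.
\end{theorem}

\begin{proof}
We apply Prop.~\ref{prop:asym} with $\bs\xi=\frac12\sum u_l\bs v_{\lambda_l}$. Only the derivative remains to be computed. At the critical point put $Z=y+\xi+\ii\alpha$ and $Z''=\log(1-\ee^{-Z})$. As in eq.~\eqref{dS}, the critical point equation says that $\bs Z-\ii\bs\alpha-\bs\xi\in L_\mu\otimes\C$, \emph{i.e.}, $H_e(\bs Z)=2\pi\ii$ and $H_{\mu_l}(\bs Z)=u_l$. Differentiation of eq.~\eqref{S} gives
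\begin{equation*}
\dd\mathcal S=\ii\,\omega\bigl(\bs Z-\ii\bs\alpha-\tfrac12\bs\xi,\ \dd\bs\xi\bigr).
\end{equation*}
Since $\omega(\bs\xi,\dd\bs\xi)=0$ and $H_{\lambda_l}(\bs\alpha)=0$, this is the stated formula.
\end{proof}

Thus $\mathcal S(u)-\mathcal S(0)$ is a constant multiple of the Neumann--Zagier potential, as proposed in Ref.~\cite{H07}.

\section{Topological Invariance}\label{sec:inv}

For a vector $\bs\theta$ of positive angles, with no condition at the edges, we write $\T_{c_b\bs\theta/\pi}\Psi=\Psi_{\bs\theta}=\bigotimes_j\psi_{\theta_j}$. By Prop.~\ref{prop:ext}, for small real $x$,
\begin{equation}\label{limit}
J(x)=\lim_{\bs\theta\to\bs\alpha}\delta_{L_\mu}(\T_{\bs x}\Psi_{\bs\theta}).
\end{equation}
So we may compare triangulations at the level of Schwartz functions.

We first note that the labelling in eq.~\eqref{limit} is immaterial. The automorphism $(\mathsf CF)(p)=\ee^{\pi\ii p^2}\int F(s)\,\ee^{2\pi\ii sp}\,\dd s$ of the Schwartz space satisfies
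\begin{equation*}
\mathsf C\,\T_{(a,a'')}=\T_{(a'',a')}\,\mathsf C,\qquad
\mathsf C\,\psi_{(\theta,\theta'')}\doteq\psi_{(\theta'',\theta')},
\end{equation*}
the second by eq.~\eqref{fourier}. By the uniqueness of $\delta_L$, a cyclic relabelling of a tetrahedron preserves eq.~\eqref{limit} up to $\doteq$.

\begin{prop}\label{prop:23}
If two nearly geometric triangulations differ by a 2--3 move, their functions $J$ agree up to $\doteq$.
\end{prop}

\begin{proof}
For positive angles this is the pentagon identity of Refs.~\cite{AK,D13}, which we recall in our notation. Let the tetrahedra $1,2,3$ have their unprimed labels on the central edge. When these labels have sum $0$ (or $2\pi$, for angles), the two tetrahedra $4,5$ receive the labels
\begin{equation}\label{phi}
a_4=a_2'+a_3'',\qquad a_4''=a_3'+a_1'',\qquad a_5=a_2''+a_3',\qquad a_5''=a_1''+a_2' .
\end{equation}
This map $\phi$, extended by the identity on the other tetrahedra, preserves all $H_e$ and $H_\gamma$. So it maps the subspace $\widehat L_\mu$ of the larger triangulation into $L_\mu$, and it preserves eq.~\eqref{x}. It also matches the two vectors $\bs\alpha$, since non-negative angles with sum $\pi$ are determined by the shape.

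The formula
\begin{equation*}
(\mathsf PF)(p_1,p_2,p_3)=\ee^{\pi\ii p_3^2}\int F(p_1-s,s)\,\ee^{-\pi\ii s^2-2\pi\ii p_2s}\,\dd s
\end{equation*}
defines an isomorphism from the Schwartz space of $\R^2$ to that of the plane $p_1+p_2+p_3=0$. Let $\mathsf R$ be restriction to this plane followed by $\mathsf P^{-1}$. A shift of $s$ shows that $\mathsf R\,\T_{\bs a}=\T_{\phi(\bs a)}\mathsf R$ when $a_1+a_2+a_3=0$. Hence $\delta_{L_\mu}\circ\mathsf R$ is a nonzero multiple of $\delta_{\widehat L_\mu}$.

Next, eq.~\eqref{pent} with $x_i=p_i+c_b\theta_i/\pi$ and $s\in\R+c_b\theta_5/\pi$ says that $\mathsf R\Psi_{\bs\theta}\doteq\Psi_{\phi(\bs\theta)}$ for positive angles with $\theta_1+\theta_2+\theta_3=2\pi$. Therefore
\begin{equation*}
\delta_{\widehat L_\mu}(\T_{\bs x}\Psi_{\bs\theta})\doteq\delta_{L_\mu}(\T_{\phi(\bs x)}\Psi_{\phi(\bs\theta)}).
\end{equation*}
We let $\bs\theta$ tend to $\bs\alpha$ along a segment, starting from positive angles which equal $(\frac{2\pi}3,\frac\pi6,\frac\pi6)$ on the three tetrahedra.
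\end{proof}

\begin{prop}\label{prop:02}
In the construction of Prop.~\ref{prop:EP}, the insertion of a flip followed by its inverse preserves $J$ up to $\doteq$.
\end{prop}

\begin{proof}
Call the new flat tetrahedra $1$ and $2$. They share an edge of degree two, for which $H=a_1+a_2$. The old diagonal splits in two, and for one half $H=a_1+h$, where $h$ is a sum of old labels. Each side of the quadrilateral gains $a_1'+a_2''$ or $a_1''+a_2'$, and so, up to sign, does a peripheral curve each time it crosses the quadrilateral.

We lift an old vector $\bs a$ with all $H_e=0$ to $\widehat{\bs a}$ by
\begin{equation*}
a_1=-a_2=-h(\bs a),\qquad a_1''=-a_1,\qquad a_2''=0 .
\end{equation*}
Then $\widehat{\bs a}$ has all $H_e=0$, and it has the same $H_\gamma$ as $\bs a$.

The new distribution $\widehat\delta=\delta_{\widehat L_\mu}$ is a measure carried by $p_2=-p_1$. We may thus apply it to $F\otimes f$, where $F$ is a Schwartz function of the old variables and $f$ one of $p_1$. On such functions $\T_{\widehat{\bs a}}$ acts by $\T_{\bs a}$ on $F$ and by
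\begin{equation*}
f(p_1)\mapsto\ee^{-2\pi\ii a_1p_1-\pi\ii a_1^2}f(p_1+a_1),
\end{equation*}
which fixes $f_0=\ee^{\pi\ii p_1^2}$.

Invariance under the vector of the edge with $H=a_1+h$ gives $\widehat\delta(F\otimes p_1f)=\widehat\delta(\mathsf DF\otimes f)$, where $\mathsf D$ is a first order operator in the old variables. Hence
\begin{equation*}
\widehat\delta(F\otimes f)=\widehat\delta\Bigl((1+\mathsf D^2)F\otimes\frac{f}{1+p_1^2}\Bigr).
\end{equation*}
The right side makes sense for bounded continuous $f$, and it is continuous under bounded pointwise convergence. So $F\mapsto\widehat\delta(F\otimes f_0)$ is a tempered distribution invariant under $L_\mu$, and it equals $C_0\,\delta_{L_\mu}$ for some $C_0\in\C$.

As the angles of the two new tetrahedra tend to $(\pi,0,0)$, the function $\psi_{\theta_1}(p_1)\psi_{\theta_2}(-p_1)$ tends boundedly to $\psi(c_b+p_1)\psi(c_b-p_1)\doteq f_0$, by eqs.~\eqref{infty} and~\eqref{inv}. We take this limit first in eq.~\eqref{limit}, with the vector $\widehat{\bs x}$, and find that the new function is $\doteq C_0J$. It is not zero by Thm.~\ref{thm:main}, so $C_0\neq0$.
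\end{proof}

\begin{theorem}\label{thm:inv}
All canonical triangulations of $M$ give the same function $J$ up to $\doteq$. Thus $J$ is a topological invariant of the oriented manifold $M$ with the curves $\mu_l,\lambda_l$.
\end{theorem}

\begin{proof}
By Mostow--Prasad rigidity the Epstein--Penner decomposition is determined by the topology. We connect the remaining choices as in Ref.~\cite{GHRS}, checking that every step is nearly geometric.

The associahedron is simply connected. Hence two sequences of flips with the same ends are related by inserting or deleting a flip and its inverse, by commuting disjoint flips, and by exchanging two flips in a pentagon for the other three. The first operation is Prop.~\ref{prop:02}. The second does not change the triangulation. The third is a 2--3 move, to which Props.~\ref{prop:EP} and~\ref{prop:23} apply.

We next regard a cell as a convex polytope in the Klein model. By flipping diagonals in the faces away from the cone point, any cone triangulation is turned into a pulling triangulation, which is regular. Any two regular triangulations are connected by bistellar flips~\cite[Ch.~7]{GKZ}. The vertices lie on a sphere, so each of these flips is of one of three kinds.
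\begin{itemize}
\item A 2--3 move among tetrahedra of positive volume.
\item A change of diagonal in the base of a quadrilateral pyramid, the base lying in a face of the cell. The 2--3 move on the two tetrahedra of the pyramid makes this change, and it adds one flat tetrahedron to the sequence of flips on that face.
\item A change of diagonal in the common base of two pyramids. This is a 2--3 move in one pyramid followed by a 3--2 move in the other. The intermediate triangulation has one extra flat tetrahedron. Its diagonals are interior to the cell and meet no other flat tetrahedron, so (b) holds if we place it first.
\end{itemize}
In each case Prop.~\ref{prop:23} applies.
\end{proof}

One may remove the ambiguity $\doteq$ by requiring $A_0(0)=1$ and $\im\mathcal S(0)=0$ in eq.~\eqref{main}.

\section{Andersen--Kashaev Conjecture}\label{sec:AK}

Let $M$ be the complement of a hyperbolic knot in $S^3$, with meridian $\mu$ and longitude $\lambda$. Let $b>0$ and $\hbar=(b+b^{-1})^{-2}$. An \emph{angle structure} is a vector $\bs\theta$ of positive angles with $H_e(\bs\theta)=2\pi$ for all $e$.

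A triangulation $X$ is \emph{ordered} if the vertices of each tetrahedron $T$ are numbered $0,1,2,3$ and the gluings respect the order. Then $T$ has a sign $\epsilon=\pm1$. Let $\theta_{ij}$ be its angles, and let $x_i$ be a real variable attached to the face of $X$ opposite to its vertex $i$. The partition function of Ref.~\cite{AK}, written as in Ref.~\cite{BGP}, is
\begin{equation}\label{AK}
\mathcal Z_\hbar(X,\bs\theta)=\int\dd x\,\dd t\ \prod_T\ee^{2\pi\ii\epsilon x_0t}\,\delta(x_0-x_1+x_2)\,\delta(x_2-x_3+t)\,
\frac{\ee^{\theta_{03}t/\sqrt\hbar}}{\Phi_b\bigl(t-\frac{\ii\epsilon(\pi-\theta_{01})}{2\pi\sqrt\hbar}\bigr)^{\epsilon}},
\end{equation}
with one variable $t$ for each tetrahedron.

\begin{conj}[\cite{AK}, in the form of \cite{BGP}]\label{conj}
There are a triangulation $X$ of $M$ with angle structures and a function $J_X$ such that, for every angle structure $\bs\theta$,
\begin{equation}\label{AK1}
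|\mathcal Z_\hbar(X,\bs\theta)|=\left|\int_{\R+\frac{\ii H_\mu(\bs\theta)}{2\pi\sqrt\hbar}}J_X(x)\,\exp\Bigl(\frac{xH_\lambda(\bs\theta)}{2\sqrt\hbar}\Bigr)\dd x\right|,
\end{equation}
and such that $2\pi\hbar\log|J_X(0)|\to-\Vol(M)$ as $\hbar\to0$.
\end{conj}

The full conjecture has a further clause on one-vertex triangulations of $S^3$, which we do not treat. The next proposition replaces the FAMED hypothesis.

\begin{prop}\label{prop:AK}
For every ordered triangulation of $M$, and one of the two orientations of $M$, we have
\begin{equation}\label{free}
\mathcal Z_\hbar(X,\bs\theta)\doteq\delta_{L_\lambda}(\Psi_{\bs\theta}).
\end{equation}
\end{prop}

\begin{proof}
We put the labels $(a,a',a'')$ on the edges $(01,02,03)$ if $\epsilon=-1$, and on $(01,03,02)$ if $\epsilon=1$. This fixes the orientation. Let $p=\epsilon t$. Up to $\doteq$, the last factor in eq.~\eqref{AK} is $\psi_\theta(p)$ for $\epsilon=-1$, and by eq.~\eqref{inv} it is $\ee^{-\pi\ii p^2}\psi_\theta(p)$ for $\epsilon=1$. So $\mathcal Z_\hbar\doteq\mathcal K(\Psi_{\bs\theta})$, where $\mathcal K=\int\dd x\prod_TK_T$ and
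\begin{equation*}
K_T=\ee^{2\pi\ii x_0p-\pi\ii(1+\epsilon)p^2/2}\,\delta(x_0-x_1+x_2)\,\delta(x_2-x_3+\epsilon p).
\end{equation*}

Take real weights $s_{ij}$ on the six edges of $T$, and let $\sigma,\sigma',\sigma''$ be their sums over the pairs of opposite edges. For the face $i<j<l$ opposite to the vertex $m$ we put $\xi_m=s_{jl}-s_{il}$ and $\eta_m=s_{ij}-s_{il}$. We also put $(a,a'')=(\sigma'-\sigma'',\sigma-\sigma')$. Then
\begin{gather*}
\xi_0-\xi_1+\xi_2=0,\qquad\xi_3-\xi_2=\eta_0-\eta_1=\epsilon a,\\
\eta_2=\eta_1+\eta_3,\qquad a''=\xi_0+\eta_3-\tfrac12(1+\epsilon)\,a,
\end{gather*}
and these identities give
\begin{equation}\label{ann}
\Bigl(\sum_m\xi_m\frac{\partial}{\partial x_m}+a\frac{\partial}{\partial p}\Bigr)K_T
=2\pi\ii\Bigl(\epsilon\sum_m(-1)^m\eta_mx_m+a''p\Bigr)K_T .
\end{equation}
Weights modulo constants form a space of dimension five, so eq.~\eqref{ann} describes the whole Lagrangian subspace of the Gaussian kernel $K_T$.

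The signs $\epsilon(-1)^m$ on the two sides of a face are opposite. Hence the face terms match exactly when the weights on the two sides of each face differ by a constant. Let $\mathcal W$ be the space of such systems of weights, modulo a constant on each tetrahedron. We claim that $s\mapsto\bs a$ is an isomorphism $\mathcal W\to L_\lambda$. Its injectivity is the transversality condition for contracting Gaussian kernels, under which the contraction is a nonzero multiple of the Gaussian kernel of the image~\cite{GS}. So the claim implies eq.~\eqref{free}.

The constants on the faces form a cocycle on the dual complex. This gives a surjection $\mathcal W\to H^1(M;\R)=\R$, whose kernel consists of weights on the $N$ edges of $X$ modulo a constant. Thus $\dim\mathcal W=N$, and it suffices to show that the image contains $L_\lambda$.

For $\bs q\in V$, the number $\omega(\bs q,\bs a)$ is the sum of weight times label over the edges of all tetrahedra. So the indicator of an edge $e$ is mapped to $\bs v_e$. In general the sum is half of the analogous sum over the corners of the cusp triangles, and this depends only on the simplicial cocycle formed by the differences of $s$ on the cusp torus. Coboundaries contribute combinations of the $H_e(\bs q)$, and the intersection cocycle of $\lambda$ contributes $\pm H_\lambda(\bs q)$. A nonzero class in $H^1(M;\R)$ restricts to a nonzero multiple of the class of this cocycle. Therefore the image contains $\bs v_\lambda$ too.
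\end{proof}

The right side of eq.~\eqref{free} involves no ordering, and we take it as the definition of $\mathcal Z_\hbar$ for an arbitrary triangulation. It is the form of the partition function used by Dimofte~\cite{D13,D15}.

\begin{theorem}\label{thm:AK}
Conjecture~\ref{conj} holds for every nearly geometric triangulation $X$ which has an angle structure, with $J_X$ a constant multiple of the analytic continuation of $J$. In particular:
\begin{itemize}
\item[(i)] with the definition~\eqref{free}, it holds for every hyperbolic knot in $S^3$, and $J_X$ is the invariant of Thm.~\ref{thm:inv};
\item[(ii)] with the definition~\eqref{AK}, it holds for every knot whose complement has an ordered geometric triangulation.
\end{itemize}
\end{theorem}

\begin{proof}
Put $\bs v=\bs v_\lambda/2$. For a Schwartz function $F$, the function $t\mapsto\delta_{L_\mu}(\T_{t\bs v}F)$ is bounded on $\R$. Replacing $F$ by $\T_{s\bs v_\mu}F$ multiplies it by $\ee^{2\pi\ii st}$. Differentiating in $s$, we see that it decreases rapidly. By Fourier inversion its integral cannot vanish for all $F$. That integral is invariant under $L_\lambda$, so
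\begin{equation}\label{ml}
\delta_{L_\lambda}(F)=C_0\int_\R\delta_{L_\mu}(\T_{t\bs v}F)\,\dd t,\qquad C_0\neq0 .
\end{equation}

For $\bs a\in L_\mu\otimes\C$, the expression $\delta_{L_\mu}(\T_{\bs a}\T_{x\bs v}\T_{\bs w_0}\Psi)$ is holomorphic where $\bs a+x\bs v+\bs w_0\in\Omega$. It is independent of real shifts of $\bs a$, hence of $\bs a$. Given an angle structure $\bs\theta$, we write
\begin{equation*}
\frac{c_b}{\pi}(\bs\theta-\bs\alpha)=\bs a+m\bs v,\qquad\bs a\in c_bL_\mu,\qquad m=\frac{\ii H_\mu(\bs\theta)}{2\pi\sqrt\hbar}.
\end{equation*}
So the expression defines a holomorphic function of $x$ on the strip swept out by the lines $\R+m$. Angle structures form a convex set which accumulates at $\bs\alpha$, so by Prop.~\ref{prop:ext} this function is the analytic continuation of $J$.

Now $\omega(\bs v,\bs a)=-c_bH_\lambda(\bs\theta)/2\pi$. Moving $\T_{\bs a}$ to the left, we obtain
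\begin{equation*}
\delta_{L_\mu}(\T_{t\bs v}\Psi_{\bs\theta})\doteq\exp\Bigl(\frac{(t+m)H_\lambda(\bs\theta)}{2\sqrt\hbar}\Bigr)J(t+m).
\end{equation*}
With eq.~\eqref{ml} this proves eq.~\eqref{AK1}. The limit follows from Thm.~\ref{thm:main}, as $\hbar/b^2\to1$ when $b\searrow0$.

For (i) we use the theorem of Hodgson, Rubinstein and Segerman~\cite{HRS}. They show that for a hyperbolic link complement in $S^3$, the conings of the Epstein--Penner cells and the flips on the faces can be chosen so that the resulting triangulation has an angle structure. This triangulation is canonical in our sense. For (ii) we use Prop.~\ref{prop:AK} and the angle structure $\bs\alpha$.
\end{proof}

\section{Examples}

\subsection{Figure-Eight Knot}

There are two tetrahedra with $Z_1^0=Z_2^0=\pi\ii/3$, and
\begin{equation*}
H_e=2Z_1+Z_1''+2Z_2+Z_2'',\qquad H_\mu=Z_1-Z_2' .
\end{equation*}
On $L_\mu$ we have $a_1''=a_2''=-a_1-a_2$, so that $P=\R^2$ and
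\begin{equation*}
J(0)=\int_{\R^2}\ee^{-\pi\ii(p_1+p_2)^2}\,\Psi_{\bs\alpha}(p)\,\dd p_1\,\dd p_2 .
\end{equation*}
With $\zeta=\ee^{-2\pi\ii/3}$, the Hessian of $S$ at $y^0=0$ has determinant $-\zeta(\zeta+2)$, of modulus $\sqrt3$. We recover the result of Ref.~\cite{AK},
\begin{equation*}
|J(0)|\sim3^{-1/4}\exp\Bigl(-\frac{2.02988\ldots}{2\pi b^2}\Bigr).
\end{equation*}

\subsection{Gauge Group $PGL(n)$}

The gluing equations for $PGL(n,\C)$ replace each tetrahedron by $\binom{n+1}{3}$ small ones, indexed by $s\in\mathbb Z_{\geq0}^4$ with $s_0+\dots+s_3=n-2$~\cite{GGZ,DGG}. The edges of a small tetrahedron sit at the lattice points $s+(1,1,0,0)$, and so on. There is one equation for each lattice point other than a vertex, and there are $n-1$ equations for each meridian. Their linear parts cut out a Lagrangian subspace $L^{(n)}$~\cite{GZi}, and eq.~\eqref{state} is then the state integral of Ref.~\cite{DGG}. Giving every small tetrahedron the shape of the large one solves the equations; this is the solution attached to the $(n-1)$-th symmetric power of the holonomy~\cite{GGZ}. Let $G^{(n)}$ be the corresponding function~\eqref{G}.

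\begin{coro}
For every $n\geq2$ and every canonical triangulation of a cusped hyperbolic 3-manifold $M$, the function $G^{(n)}$ extends holomorphically to $0$, and
\begin{equation*}
\lim_{b\searrow0}2\pi b^2\log\bigl|G^{(n)}(0)\bigr|=-\binom{n+1}{3}\Vol(M).
\end{equation*}
\end{coro}

\begin{proof}
By Props.~\ref{prop:ext} and~\ref{prop:asym} it suffices to check tameness. We keep the order of the flat tetrahedra from Prop.~\ref{prop:EP}. Inside the one which removes the diagonal $01$, we order the small tetrahedra by increasing $s_2+s_3$.

The equation at $s+(1,1,0,0)$ contains the label $a_s$ once. Its other terms from the same large tetrahedron have smaller $s_2+s_3$. If the point lies on the boundary of the large tetrahedron, it is on the edge $01$ or inside one of the faces $012$ and $013$. The remaining terms then belong to non-flat or earlier tetrahedra.
\end{proof}

\end{document}
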